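\documentclass{amsart}
\usepackage{amsmath,amsthm,amsfonts,amssymb}

\newcommand{\F}{\mathbb{F}}
\newcommand{\A}{\mathbb{A}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cE}{\mathcal{E}}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\FT}{FT}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\codim}{codim}
\DeclareMathOperator{\SU}{SU}
\DeclareMathOperator{\PSU}{PSU}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}
\newtheorem{proposition}{Proposition}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newtheorem{conjecture}{Conjecture}
\newtheorem{definition}{Definition}

\begin{document}
\title{All the rational functions which are APN infinitely often}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that an APN function on $\F_q$, $q=2^m$, given by a rational function of degree less than $cq^{1/4}$ is equivalent to a Gold function, a Kasami function or the inverse function. Here $c$ is an absolute constant. The special case of polynomials gives the conjecture of Aubry, McGuire and Rodier. We also determine the non-quadratic Boolean functions of small degree whose Walsh transform has a smaller fourth moment than a random function. These include the non-quadratic bent functions of small degree.
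\end{abstract}

\maketitle

\section{Introduction}

Let $q=2^m$. A function $F:\F_q\to\F_q$ is almost perfect nonlinear (APN) when, for all $a\neq0$ and all $b$, the equation
\[ F(x+a)+F(x)=b \]
has at most two solutions. Such functions are the S-boxes which best resist differential cryptanalysis \cite{Nyb}, and their classification is a central problem of the subject \cite{Car}. It is made up to the following equivalences, which preserve the APN property.

\begin{definition}(\cite{CCZ,Car})
Two functions are CCZ-equivalent if an $\F_2$-affine permutation of $\F_q^2$ maps one graph onto the other. This holds in particular for $F$ and $A_1\circ F\circ A_2+A_3$, where the $A_i$ are $\F_2$-affine and $A_1,A_2$ are bijective. These two functions are called EA-equivalent.
\end{definition}

A polynomial which is APN over infinitely many extensions of its field of definition is called exceptional. The monomials with Gold exponent $2^k+1$ or Kasami exponent $4^k-2^k+1$ are exceptional, since they are APN when $\gcd(k,m)=1$.

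\begin{conjecture}\label{conj}(Aubry, McGuire and Rodier \cite{AMR})
Every exceptional APN polynomial is CCZ-equivalent to a Gold or a Kasami function.
\end{conjecture}

A third function is APN infinitely often: the inverse $x^{-1}$, for $m$ odd. The conjecture does not see it, because its degree as a polynomial is $q-2$. As a rational function it has degree one. We therefore treat all rational functions $f\in\F_q(x)$. Following Rodier \cite{Rod1}, we attach to $f$ the function
\[ \phi(x,y,z)=\frac{f(x)+f(y)+f(z)+f(x+y+z)}{(x+y)(y+z)(z+x)}. \]

\begin{definition}
We call $f$ geometrically APN over $\F_q$ if $\phi\neq0$ and the numerator of $\phi$ has no absolutely irreducible factor defined over $\F_q$, except possibly $x+y$, $y+z$ and $z+x$.
\end{definition}

An APN function of small degree is geometrically APN. We shall find the form of every function with this property. We first recall what was known.

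\section{The state of the art}

Write $\phi_e$ for the function $\phi$ attached to $x^e$.

\begin{theorem}\textbf{(Hernando and McGuire \cite{HM})}
An exceptional APN monomial of odd degree has a Gold or Kasami exponent.
\end{theorem}

\begin{theorem}\textbf{(Aubry, McGuire and Rodier \cite{AMR})}
If an exceptional APN polynomial has odd degree, this degree is a Gold or Kasami exponent. If its degree is twice an odd number, it has no term of odd degree.
\end{theorem}

After work of Delgado and Janwa \cite{DJ}, the case of a Gold degree was settled by Agrinsoni, Janwa and Delgado \cite{AJD1}. They also obtained partial results for Kasami degrees \cite{AJD2}. Among the degrees divisible by $4$, the degrees $12$ and $20$ are treated in \cite{Rod2,Cau1}, and there are the following two results.

\begin{theorem}\textbf{(Caullery \cite{Cau2})}
No polynomial of degree $4e$, with $e>3$ and $\phi_e$ absolutely irreducible, is exceptional APN.
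\end{theorem}

\begin{theorem}\textbf{(Aubry, Herbaut and Issa \cite{AHI})}
Let $r\geq2$, $l\geq1$ and $\gcd(r,l)\leq2$. No polynomial of degree $2^r(2^l+1)$ with nonzero second coefficient is exceptional APN.
\end{theorem}

The question for rational functions was studied by Bartoli, Fatabbi and Ghiandoni \cite{BFG}, who excluded several families.

We use none of these results. Our method belongs to the study of the monodromy of exponential sums by Katz \cite{Ka1,Ka2}, \v Such \cite{Such}, Rojas-Le\'on \cite{RL} and Katz and Tiep \cite{KT}. For polynomials, the reduction made in Lemma \ref{prim} is due to \v Such. The use of slopes to bound the representations of a monodromy group, in any characteristic, is taken from this line of work; see \cite[\S2]{AKNOT}.

\section{Our main result}

\begin{theorem}\label{main}
There is an absolute constant $c>0$ with the following property. Let $F:\F_q\to\F_q$ be APN. Suppose that $F$ agrees, outside the poles, with a nonconstant $f\in\F_q(x)$ of degree less than $cq^{1/4}$. Then $F$ is EA-equivalent to a Gold function, a Kasami function or the inverse function.
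\end{theorem}

\begin{corollary}\label{cor1}
Conjecture \ref{conj} is true. Moreover, for $m$ even, no rational function of degree less than $cq^{1/4}$ gives an APN permutation of $\F_q$.
\end{corollary}

Let $\F$ be an algebraic closure of $\F_2$. A polynomial $L=\sum c_ix^{2^i}$ is called additive, and its adjoint is $L^*(b)=\sum(c_ib)^{2^{-i}}$. An affine polynomial is an additive polynomial plus a constant. Theorem \ref{main} follows from an identity of rational functions.

\begin{theorem}\label{geom}
If $f$ is geometrically APN over $\F_q$, then
\[ f=L(A^d)+A_1, \]
where $L\in\F_q[x]$ is additive, $A,A_1\in\F_q[x]$ are affine, and $d$ is a Gold exponent, a Kasami exponent or $-1$.
\end{theorem}

We shall look at the components $\Tr(bf(x))$ one at a time. Let $\varepsilon$ run over the functions $x^j$ and $(x+p)^{-j}$, with $j>0$ odd and $p\in\F$. Modulo the functions $h^2+h$, every $g\in\F(x)$ is a unique linear combination of the $\varepsilon$, its \emph{reduced form}. We write $g\sim g'$ if the reduced forms differ by a multiple of $x$. A polynomial is \emph{quadratic} if its exponents have binary weight at most $2$. For $g\in\F_q(x)$, put
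\[ W_g(a)=\sum_{x}(-1)^{\Tr(g(x)+ax)},\qquad M(g)=q^{-3}\sum_{a\in\F_q}W_g(a)^4, \]
where $x$ runs over the elements of $\F_q$ which are not poles. This moment is close to $3$ for a random Boolean function, and equals $1$ for a bent function.

\begin{theorem}\label{bool}
Let $g\in\F_q(x)$ have a reduced form which is not a quadratic polynomial. Then
\[ M(g)\geq 3-Cq^{-1/2}, \]
with $C$ depending only on $\deg g$, unless $g\sim A^d$, where $A\in\F[x]$ is a separable affine polynomial and $d=-1$ or $d=4^k-2^k+1$ with $k\geq2$.
\end{theorem}

\begin{corollary}\label{cor2}
If $\Tr(g(x))$ is bent and $q$ is large in terms of $\deg g$, then either the reduced form of $g$ is a quadratic polynomial, or $g\sim A^d$ with $A$ affine and $d$ a Kasami exponent.
\end{corollary}

The second case does occur: these are the bent functions of Dillon and Dobbertin \cite{DD}.

The proof has three steps. Sections \ref{s4} to \ref{s6} prove Theorem \ref{bool}. They use the classification of finite simple groups, in Section \ref{s6} only. Section \ref{s7} deduces Theorem \ref{geom} when $f$ is not a quadratic polynomial. Section \ref{s8} treats quadratic polynomials by a different method. We conclude in Section \ref{s9}.

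\section{The moment condition}\label{s4}

In Sections \ref{s4} to \ref{s6}, the function $g\in\F_q(x)$ is in reduced form and is not a quadratic polynomial. Passing to the reduced form changes $W_g$ only by a sign and a bounded term.

Let $\cL(g)$ be the $\ell$-adic Artin--Schreier sheaf of $g$, and put $\cL_u=\cL(ux)$. Let $I$ be the inertia group at infinity and $I^t$ its upper ramification groups. We write $I^{1+}$ for the closure of $\bigcup_{t>1}I^t$, and $\End^0$ for the endomorphisms of trace zero. Isomorphisms of sheaves are over $\F$. We use the following properties of the Fourier transform $\FT$ (\cite{Lau}, \cite[Ch.~7]{Ka2}).
\begin{itemize}
\item It is involutive, preserves irreducibility and commutes with duality. It exchanges translation by $u$ and tensor product with $\cL_u$. It exchanges pull-back by an additive polynomial and push-forward by its adjoint.
\item Let $\cL$ have rank one, with Swan conductors $s_p$ at its finite singularities. If its Swan conductor at infinity is $D+1\geq2$, then $\FT(\cL)$ is lisse on $\A^1$ of rank $D+\sum(s_p+1)$. At infinity, it has $D$ slopes equal to $1+1/D$, and the others are at most $1$.
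\item If the Swan conductor of $\cL$ at infinity is at most $1$, then $\FT(\cL)$ has rank $\sum(s_p+1)$ and all its slopes at infinity are at most $1$.
\end{itemize}

Let $V=\FT(\cL(g))$. Its trace function is $-W_g$. It is generically the $H^1$ of the curve $y^2+y=g(x)+ax$, so it is symplectic and pure of weight one. Its geometric monodromy group $H\subset\mathrm{Sp}(V)$ is irreducible, and $H^0$ is semisimple \cite{Del}. Hence $H$ has finite index in its normalizer.

The normalized Frobenius elements lie in one coset $\gamma H$. Let $\mu$ be the trace of $\gamma$ on the $H$-invariants of $V^{\otimes4}$. After passing to compact forms, $\mu$ is the mean of $\chi^4$ on $\gamma H$, where $\chi$ is the character of $V$. This character is real, and the mean of $\chi^2$ on $\gamma H$ is $1$.

\begin{lemma}\label{moment}
The number $\mu$ is an integer, and $M(g)=\mu+O(q^{-1/2})$ with a constant depending only on $\deg g$. If $H$ is finite, then $g$ is a polynomial.
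\end{lemma}

\begin{proof}
The estimate is the trace formula for $V^{\otimes4}$, with Deligne's bound on $H^1_c$. The eigenvalues of Frobenius on $H^2_c$ are $q^3$ times roots of unity. They are the reciprocal poles of modulus $q^3$ of an $L$-function with rational coefficients. So $\mu$ is a rational algebraic integer.

If $H$ is finite, the curves $y^2+y=g(x)+ax$ are supersingular. By the Deuring--Shafarevich formula, the function $g(x)+ax$ then has only one pole.
\end{proof}

To prove Theorem \ref{bool}, we must therefore find the $g$ with $\mu\leq2$. For a lisse sheaf $\cF$ on $\A^1$, over $\overline{\mathbb Q}_\ell$ or $\overline{\F}_\ell$ with $\ell$ odd, put
\[ \rho(\cF)=\sum_{\text{slopes }\lambda>1}(\lambda-1)=\int_1^\infty\codim\cF^{I^t}\,dt. \]
This is an integer by the Hasse--Arf theorem.

\begin{lemma}\label{rho}
If $\cF$ is irreducible and $\rho(\cF)=0$, then $\cF\cong\cL_u$ for some $u$. If the slopes of $\cF$ are at most $1+1/D$, then $\codim\cF^{I^{1+}}\geq D\rho(\cF)$.
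\end{lemma}

\begin{proof}
If all the slopes are at most $1$, some $\cF\otimes\cL_u$ has a slope less than $1$ \cite[8.5.7]{Ka1}. Its Euler characteristic $\chi_c$, which is the rank minus the Swan conductor, is then positive. So $H^2_c\neq0$ and $\cF\otimes\cL_u$ is trivial. The second assertion is clear.
\end{proof}

Let $\pi:Y\to\A^1$ be a connected finite \'etale cover with $\rho(\pi_*\overline{\mathbb Q}_\ell)=0$. By the lemma, $\pi_*\overline{\mathbb Q}_\ell$ is a sum of sheaves $\cL_u$. Hence $Y=\A^1$ and $\pi$ is an additive polynomial.

\begin{lemma}\label{prim}
Suppose that the polynomial part of $g$ has degree at least $3$. Then $V=\pi_*U$, where $\pi$ is additive and $U=\FT(\cL')$ is lisse on $\A^1$ and primitive, that is, not induced. The sheaf $\cL'$ has rank one, and $\cL(g)$ is its pull-back by an additive polynomial. With $D$ and $s_p$ attached to $\cL'$ as above, the following hold.
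\begin{enumerate}
\item[(a)] The dual $U^\vee$ is a translate of $U$. If $U^\vee\cong U$, then $\cL'=\cL(g')$ for some $g'$, and $U$ is symplectic.
\item[(b)] The $s_p$ are odd, and $D$ is even or equal to $1$. If $\cL'$ has no finite singularity, then $D\geq6$.
\item[(c)] Every irreducible constituent of $\End^0U$ has $\rho\geq1$.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $V=\pi_*U$ with $\pi:Y\to\A^1$ of maximal degree, and let $r$ be the rank of $U$. The dimension of $V^{I^t}$ is at most $r$ times the number of orbits of $I^t$ on a fibre of $\pi$. Hence $1=\rho(V)\geq r\rho(\pi_*\overline{\mathbb Q}_\ell)$. If $r=1$, then $H$ is finite, so $g$ is a polynomial, $V^{I^t}=0$ for $t$ near $1$, and the inequality is strict. In all cases $\pi$ is additive. Fourier inversion gives $\cL'$.

The square of $\cL'$ becomes trivial on an additive cover, so it is some $\cL_c$. This gives (a). It also shows that $\cL'$ is the product of some $\cL(g')$, with $g'$ reduced, and the sheaf attached to the Witt vector $(cx,0)$. The latter has Swan conductor $2$ if $c\neq0$. If $g'$ were a polynomial of degree at most $5$, the addition law of Witt vectors would make $g$ quadratic. This gives (b).

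Finally, if $\cL_u\subset\End^0U$, then $u\ne0$ and $U\cong U\otimes\cL_u$, so $U$ is induced. This gives (c).
\end{proof}

We write $G$ for the geometric monodromy group of $U$. Every representation of $G$ has slopes at most $1+1/D$. By Lemma \ref{rho}:
\begin{equation}\label{small}
\text{an irreducible representation of $G$ of dimension less than $D$ is some $\cL_u$.}
\end{equation}

\section{Infinite monodromy and the inverse function}\label{s5}

\begin{proposition}\label{infinite}
If $H$ is infinite, then $\mu\geq2$. If moreover $\mu=2$, then $g\sim A^{-1}$ with $A$ affine and separable.
\end{proposition}

We first describe the group.

\begin{lemma}\label{shape}
If $H$ is infinite, then $\mu\geq2$. If $\mu=2$, each irreducible $H^0$-constituent of $V$ is an external tensor power $E^{\otimes r}$, where $E$ is the standard representation of $\mathrm{SL}_2$ or the adjoint representation of $\mathrm{PGL}_3$.
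\end{lemma}

\begin{proof}
On a coset $hH^0\subset\gamma H$ we have $\chi=\sum c_\lambda\chi_\lambda$. Here $\lambda$ runs over the highest weights of $V$ fixed by $h$, and the $\chi_\lambda$ are the twisted characters, which are orthonormal on $hH^0$. The highest weights of $V$ are conjugate under $H$, so they have the same nonzero length. Hence $\chi_{2\lambda}$ occurs in $\chi^2$ with a coefficient of modulus $|c_\lambda|^2$. The constant term of $\chi^2$ is $\sum|c_\lambda|^2$. So $\mu$ is at least the mean over $h$ of
\[ \Big(\sum|c_\lambda|^2\Big)^2+\sum|c_\lambda|^4. \]
Both $\sum|c_\lambda|^2$ and the number of fixed $\lambda$ have mean $1$. By the Cauchy--Schwarz inequality, each of the two terms has mean at least $1$.

If $\mu=2$, every $h$ fixes exactly one $\lambda$, and $\chi=c_\lambda\chi_\lambda$ is real with second moment $1$ and fourth moment $2$. By a theorem of Jantzen (see \cite{KLP}), the twisted characters are, on a maximal torus, the irreducible characters of a semisimple group whose simple roots correspond to the $h$-orbits of simple roots of $H^0$. A self-dual irreducible character with fourth moment $2$ has degree $2$. So $h$ is transitive on the simple roots of the factors which act through $\lambda$, and $\lambda$ is the sum of the corresponding fundamental weights. These factors are of type $A_1$ or $A_2$.
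\end{proof}

\begin{proof}[Proof of Proposition \ref{infinite}]
Assume that $\mu=2$.

\medskip\noindent\textbf{Polynomial part of degree at most 1.}
We may suppose that this part is zero. Then $V$ is lisse outside $0$, and its rank drops by one at $0$. As $V$ is symplectic, its local monodromy at $0$ consists of transvections, which lie in $H^0$. By Lemma \ref{shape}, the isotypic components of $V$ under $H^0$ must have dimension $2$.

So $V=\pi_*U$, with $U$ of rank $2$ and $\pi$ \'etale over all of $\A^1$. The slopes of $V$ are at most $1$, so $\pi$ is additive. Thus $\cL(g)$ is an additive pull-back of a rank one sheaf $\cL'$ with $\FT(\cL')=U$. This sheaf has $2$-power order, Swan conductor at most $1$ at infinity, and $\sum(s_p+1)=2$. Therefore $\cL'=\cL(c/(x+p)+c'x)$, and $g\sim A^{-1}$.

\medskip\noindent\textbf{Polynomial part of degree at least 3.}
We derive a contradiction. Take $U$ as in Lemma \ref{prim}. It is primitive, so $U=W\otimes E^{\otimes r}$ with $G^0$ acting trivially on $W$. By Lemma \ref{prim}(b), $D$ is even and $\dim U>2$. We claim that $U$ is a tensor product of two planes, which $G$ preserves or exchanges.

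Suppose first that $\dim W>1$, or that $G$ is not transitive on the $r$ factors. Then $G$ preserves a decomposition $U=U_1\otimes U_2$ with dimensions $n_i\geq2$, where $U_1$ is the product of the factors in one orbit. If an element of $G$ acts as $g_1\otimes g_2$, with $g_1,g_2$ unitary, then
\[ \frac{2\,|\operatorname{tr}(g_1\otimes g_2)|}{n_1n_2}\leq\frac{|\operatorname{tr}g_1|^2}{n_1^2}+\frac{|\operatorname{tr}g_2|^2}{n_2^2}. \]
Averaging over $I^t$ and integrating over $t>1$, we get
\[ \frac{\rho(\End U_1)}{n_1^2}+\frac{\rho(\End U_2)}{n_2^2}\leq\frac{2\rho(U)}{n_1n_2}=\frac2{n_1n_2}. \]
By Lemma \ref{prim}(c), this forces $n_1=n_2$ and $\rho(\End U_1)=1$. So $\End^0U_1$ is irreducible. It contains the Lie algebra of the factors acting on $U_1$, hence $n_1=2$, as claimed.

Suppose now that $U=E^{\otimes r}$ with $G$ transitive on the factors. The Lie algebra $\mathfrak g\subset\End^0U$ is irreducible, and $\rho(\mathfrak g)\geq1$. So $J=I^{1+}$ does not act on $U$ by scalars. Recall that $\codim U^J=D$.

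Consider the case where $E^{\otimes r}$ is orthogonal. Then $U^\vee\not\cong U$, so $U^\vee$ is the translate of $U$ by some $c\neq0$. It is also a twist of $U$ by a character. Hence $\mathfrak g$ is invariant under this translation, and is a pull-back by $a\mapsto a^2+ca$. Such a pull-back doubles $\rho$. So in the orthogonal case
\begin{equation}\label{orth}
\rho(\mathfrak g)\geq2\quad\text{and}\quad 2D\leq\dim\mathfrak g.
\end{equation}

Let $\dim E=8$. An involution of $\mathfrak{sl}_3$ has eigenspaces of dimensions $4,4$ or $3,5$, and an exchange of two factors has eigenspaces of dimension at most $36$ on $E\otimes E$. Hence $D\geq\frac38\cdot8^r$, and \eqref{orth} gives $r=1$ and $D=4$. The last ramification group $I^{5/4}$ then acts through a group of order $2$, which fixes a nonzero vector of $\mathfrak g$. So $\rho(\mathfrak g)<2$, a contradiction.

Let $\dim E=2$, so that $r\geq2$. If $J$ moves a factor, then $D\geq2^{r-2}$. Lemma \ref{rho}, applied to the permutation representation, then shows that the $2$-group $J$ has at most $r-D$ orbits on the factors. This is impossible with $D$ even. So $J$ fixes every factor, and $D\geq2^{r-1}$. The permutation representation is a sum of sheaves $\cL_u$, so $r$ is a power of $2$. Now \eqref{orth} applies and gives $r=2$. The claim is proved.

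By the claim and \eqref{small}, $G$ preserves a symmetric form on $U$ up to a character $\cL_u$. So $\cL'^{-1}$ is the translate of $\cL'$ by $u$. Since $\dim U=4$, Lemma \ref{prim}(b) shows that $\cL'$ has exactly one finite singularity, whence $u=0$. Thus $U$ is both orthogonal and symplectic, which is absurd.
\end{proof}

\section{Finite monodromy and the Kasami functions}\label{s6}

\begin{proposition}\label{finite}
If $H$ is finite and $\mu\leq2$, then $g\sim A^d$ with $A$ affine and separable, and $d=Q^2-Q+1$ for some $Q=2^k\geq4$.
\end{proposition}

Here $g$ is a polynomial. The sheaf $U$ of Lemma \ref{prim} has even rank $D\geq6$, and all its slopes are $1+1/D$. In particular $I$ is irreducible on $U$. The Plancherel formula gives $H^1_c(\A^1,\End U)=0$, so
\begin{equation}\label{chi0}
\text{every constituent of $\End^0U$ has $\chi_c=0$.}
\end{equation}
Moreover,
\begin{equation}\label{irr}
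\text{$U$ is irreducible on $I\cap\ker\cL_u$ for every $u$.}
\end{equation}
Otherwise $U\cong U\otimes\cL_u$ on $I$, with $u\neq0$. Then $\End U\otimes\cL_u$ has $\chi_c=1$ like $\End U$, so it has a trivial constituent, against Lemma \ref{prim}(c).

The proposition follows from the next four lemmas.

\begin{lemma}\label{quasi}
The group $G$ has a quasisimple normal subgroup $S$ which is irreducible on $U$.
\end{lemma}

\begin{proof}
A normal subgroup acts isotypically on $U$. If it is neither scalar nor irreducible, $G$ preserves a decomposition $U_1\otimes U_2$ with $1<\dim U_1\leq\dim U_2$. Then $\End^0U_1$ has dimension less than $D$, against \eqref{small} and Lemma \ref{prim}(c). So the preimage $R$ of a minimal normal subgroup of $G/Z(G)$ is irreducible.

Suppose that $R/Z(G)$ is abelian. Then it is a $2$-group of order $D^2$, and $\End U$ is its regular representation. The group $G$ has an orbit of odd length on the $D^2-1$ nontrivial eigenlines. This orbit gives a summand $\pi_*\mathcal M$ of $\End^0U$, where $\pi:Y\to\A^1$ is \'etale of odd degree and $\mathcal M$ has rank one and even order. By \eqref{chi0}, $\chi_c(Y)$ is the total Swan conductor of $\mathcal M$. A tame sheaf of rank one on $\mathbb G_m$ has odd order, so $Y=\A^1$. An \'etale polynomial of odd degree has degree $1$, and this contradicts \eqref{small} and Lemma \ref{prim}(c).

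So $R/Z(G)$ is a product of $r<D$ nonabelian simple groups. Suppose that $r>1$. By \eqref{small}, $G$ permutes them through an elementary abelian $2$-group. Hence $U=U_1\otimes U_2$, where some $\ker\cL_u$ preserves the two factors and the other elements exchange them.

Put $\cE_i=\End^0U_i$. By \eqref{chi0} the slopes of $\cE_1\oplus\cE_2$ have mean $1$, and one of them exceeds $1$. So $I^1$ has nonzero invariants in $\cE_1\oplus\cE_2$. As $I^1$ exchanges the summands, these invariants inject into both. Thus $\cE_1$ and $\cE_2$ have a common constituent on $I\cap\ker\cL_u$, and $\cE_1\otimes\cE_2\subset\End^0U$ has an invariant vector for this group. This contradicts \eqref{irr}. We take $S=[R,R]$.
\end{proof}

Put $\bar S=S/Z(S)$. Let $\delta$ be the least dimension of a faithful representation of $\Aut(\bar S)$ in a characteristic other than $2$. The character $\theta$ of $S$ on $U$ has the following properties.
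\begin{enumerate}
\item[(i)] Its degree $D\geq6$ is even, its values lie in $\mathbb Q(i)$, and $\bar\theta$ is conjugate to $\theta$ under $\Aut(S)$.
\item[(ii)] Either $\theta$ is symplectic and $D\leq\delta$, or $2D\leq\delta$.
\end{enumerate}
Indeed $\cL'$ has order dividing $4$, so the Frobenius traces on $U$ lie in $\mathbb Z[i]$, and (i) follows from Chebotarev's theorem and Lemma \ref{prim}(a). If $U\cong U^\vee$, then (ii) follows from \eqref{small}. Otherwise $U^\vee$ is the translate of $U$ by some $c\neq0$. The push-forward of $U$ by $a^2+ca$ has slopes $1+1/(2D)$, and its monodromy group contains $G$ with index $2$. We apply Lemma \ref{rho} to the representations of this group.

\begin{lemma}\label{list}
Either $S=\PSU_n(Q)$ with $n$ odd, $Q$ even and $D=(Q^n-Q)/(Q+1)$, or $(S,D)$ is one of
\begin{gather*}
(\PSU_3(3),6),\quad(2.\Omega_8^+(2),8),\quad(2.G_2(4),12),\\
(2.J_2,14),\quad(2.Co_1,24),\quad(2.F_4(2),52).
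\end{gather*}
\end{lemma}

\begin{proof}
We go through the simple groups. By (i), $Z(S)$ is a $2$-group. The characters of individual groups are read from \cite{Atlas,HiM}.

\emph{Alternating groups.} We have $\delta\leq n-1$ for $A_n$, except that $\delta\leq6$ for $A_6$. The characters of even degree between $6$ and this bound are the deleted permutation characters and those of degree $8$ of $2.A_9$. They are orthogonal, so (ii) fails.

\emph{Sporadic groups.} Here $\delta$ is at most the least nontrivial degree of $\bar S$. The exceptions are $M_{12}$, $J_2$, $J_3$, $He$ and $HN$, for which it is at most twice this degree. No character of $\bar S$ satisfies (i) and (ii). For the proper covers, the degrees within the bound are $10$ and $12$ for $2.M_{12}$, $10$ for $2.M_{22}$, $6$ and $14$ for $2.J_2$, $28$ for $2.Ru$ and $24$ for $2.Co_1$. The degrees $6$, $10$ and $28$ fail (i). The degree $12$ is orthogonal and fails (ii), since $\delta\leq22$.

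\emph{Lie type over $\F_{p^e}$, $p$ odd.} The Lie algebra $\mathfrak s$, regarded over $\F_p$, gives $\delta\leq e\dim\mathfrak s$. (For $G_2(3^e)$ one takes the sum of its composition factors.) The lower bounds of \cite{LS,TZ1,Lub} leave $\mathrm{PSL}_2(5)$, $\mathrm{PSL}_2(7)$, $\mathrm{PSL}_2(9)$, $\PSU_3(3)$, $\mathrm{PSp}_4(3)$, $\mathrm{PSp}_6(3)$ and $G_2(3)$. The first three have no even degree between $6$ and the bound. For the last four the degrees are $6$, $6$, $14$ and $14$. The second and fourth of these are orthogonal and fail (ii), and the third involves $\sqrt{-3}$.

\emph{Lie type in characteristic $2$.} Let $\theta_0$ be a nontrivial unipotent character of least degree. It extends to $\Aut(\bar S)$ \cite{Mal}, so $\delta\leq\theta_0(1)$. By \cite{TZ1,Ngu,Lub}, the only irreducible characters of $\bar S$ of even degree at most $\theta_0(1)$ are $\theta_0$ and $\bar\theta_0$. So if $Z(S)=1$, then $\theta=\theta_0$ is symplectic.

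For a split group, a rational unipotent character is realizable over $\mathbb Q$ \cite{Lus}, and this applies to $\theta_0$. For ${}^2D_n$, ${}^3D_4$, ${}^2E_6$ and the unitary groups of even dimension, $\theta_0$ is a rational character of the principal series, and the same holds \cite{BC}. For ${}^2B_2$ and ${}^2F_4$, it is not real. This leaves the unitary groups of odd dimension. For the Tits group, the characters of degree $26$ involve $\sqrt{-2}$.

If $Z(S)\neq1$, the multiplier is exceptional. The faithful degrees between $6$ and $\theta_0(1)$ are $8$ for $2.\Omega_8^+(2)$, $12$ for $2.G_2(4)$, $52$ for $2.F_4(2)$, and $8$, $10$, $20$ for covers of $\mathrm{PSL}_3(4)$. For the last group the degrees $8$ and $10$ fail (i), while the degree $20$ is not real and fails (ii).
\end{proof}

\begin{lemma}\label{kurt}
If $\mu\leq2$, then $S=\PSU_3(Q)$ with $Q\geq4$ even.
\end{lemma}

\begin{proof}
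Suppose not. We first prove that
\begin{equation}\label{three}
\frac1{|S|}\sum_{s\in S}|\operatorname{tr}(hs\mid U)|^4>2
\end{equation}
for every unitary $h$ normalizing $S$. The left side is a sum of nonnegative terms, one for each $h$-stable isotypic component of $\End U$. A stable constituent of multiplicity one contributes $1$. For the six isolated groups, $\End U$ decomposes as
\begin{gather*}
1+14+21,\quad1+28+35,\quad1+65+78,\\
1+21+21'+63+90,\quad1+276+299,\quad1+1326+1377,
\end{gather*}
and \eqref{three} follows.

Let $S=\PSU_n(Q)$ with $n\geq5$. Then $U$ is a Weil representation, and we use two of its restrictions \cite{TZ2}.
\begin{itemize}
\item The stabilizer $P$ of an isotropic line has two irreducible constituents on $U$. One of them is the fixed space of the group $Z$ of transvections attached to the line. Let $e_Z$ be the projector onto it.
\item The subgroup $K=\SU_{n-1}(Q)$ has $Q$ distinct constituents on $U$. None is self-dual, and their characters agree on unipotent elements. Let $e_1,\dots,e_Q$ be their projectors.
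\end{itemize}
By the first point, exactly one constituent $\cE$ of $\End^0U$ has a $P$-fixed vector. It has multiplicity one, it is $h$-stable, and it is spanned by the traceless parts of the $e_Z$.

The group $K$ has two orbits on isotropic lines. On the orbit where $Z\subset K$, the number $\operatorname{tr}(e_ie_Z)$ does not depend on $i$. The same holds on the other orbit, because $\sum_Ze_Z$ is scalar. Hence $\cE^K=0$.

We may assume that $h$ normalizes $K$. It commutes with duality, so it fixes an even number of the $e_i$. Its trace on the $K$-invariants of $\End^0U/\cE$ is thus odd. So the character of $\End^0U/\cE$ does not vanish on $hS$, and \eqref{three} follows.

We now pass from $U$ to $V$. The pull-back of $V$ by $\pi$ is a sum of translates of $U$. The last term $R$ of the derived series of $H$ acts on each of them through $S$, since $G/S$ is solvable. Hence $R$ is a central product of quasisimple groups $R_j$, and $V$ is the orthogonal sum of the spaces $V_j=[V,R_j]$. On a coset $hR\subset\gamma H$ we get $\chi=\sum X_j$, where $X_j$ is the trace on an $h$-stable $V_j$. The $X_j$ are independent real random variables of mean zero.

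Unless $S=2.\Omega_8^+(2)$, the space $V_j$ is isotypic, and \eqref{three} gives $\mathbb EX_j^4>2(\mathbb EX_j^2)^2$ whenever $X_j\neq0$. For $2.\Omega_8^+(2)$, it may contain two of the three characters of degree $8$. It cannot contain all three, since they are permuted transitively by a $2$-group. An automorphism fixing two of them is inner. So in that case $X_j=c_1\theta_1+c_2\theta_2$ with real $c_i$, and $\mathbb EX_j^4=3c_1^4+12c_1^2c_2^2+3c_2^4$. The same inequality holds.

By independence, $\mathbb E\chi^4>2(\mathbb E\chi^2)^2$ on each coset $hR$ where $\chi\neq0$. Averaging over the cosets gives $\mu>2$.
\end{proof}

For $S=\PSU_3(Q)$ we have $D=Q(Q-1)\geq\delta$. By the proof of (ii), $U$ is self-dual. So $\cL'=\cL(g')$, where $g'$ has degree $d=Q^2-Q+1$. It remains to recover $g'$ from the group.

\begin{lemma}\label{GK}
We have $g'\sim c(x+u)^d$ for some $c,u\in\F$.
\end{lemma}

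\begin{proof}
Let $B=PT$ be a Borel subgroup of $S$, with $|P|=Q^3$, and let $Z$ be the centre of $P$. The group $G/S$ has order less than $D^2$, so it is an elementary abelian $2$-group by \eqref{small}. Thus $G/Z(G)$ is $S$ or $S.2$.

Let $\bar I$ be the image of $I$ in $G/Z(G)$. By \eqref{irr}, $\bar I\cap S$ is irreducible on $U$, so the constituents of its normal Sylow $2$-subgroup have dimension $Q$. That subgroup is therefore a full Sylow subgroup of $S$. We may suppose that $\bar I\cap S=PC$ with $C\subset T$.

\medskip\noindent\textbf{The group.}
Suppose that $G/Z(G)=S.2$. The quotient of order $2$ is some $\cL_u$, so $I^1$ contains an outer element $\tau$. It acts on $P/Z\cong\F_{Q^2}$ by a map $y\mapsto\nu y^Q$. This action commutes with that of $C$, because $[\tau,C]\subset P$. Hence $|C|\leq Q-1$.

The irreducible representations of $\bar I/Z$ then have dimension at most $2(Q-1)<D$. By the Hasse--Arf theorem their slopes are at most $1$, so $I^{1+}$ maps into $Z$. But $I^1/I^{1+}$ is central in the wild inertia group modulo $I^{1+}$, while $\tau$ acts nontrivially on $P/Z$. This is a contradiction.

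So $G=S$ or $G=\{\pm1\}\times S$. After a translation of $x$, which twists $U$ by some $\cL_u$, we have $G=S$.

\medskip\noindent\textbf{The ramification.}
The restriction of $U$ to $B$ is induced from the centralizer of $Z$, which has index $Q-1$. So it is invariant under twisting by a nontrivial character $\eta$ of the quotient. Hence $\End U$ contains $\operatorname{Ind}_B^S\eta$, which is irreducible by Mackey's criterion. As $\eta$ is tame, \eqref{chi0} shows that the cover of $\A^1$ attached to $B$ has $\chi_c=0$. This cover is $\mathbb G_m$.

Since $\pi_1(\A^1)$ has cohomological dimension one, our $S$-cover lifts to a connected $\SU_3(Q)$-cover. Let $X$ be its smooth projective model. From now on $B=PT$ lies in $\SU_3(Q)$, with $T$ cyclic of order $Q^2-1$. The cover $X/P\to X/B$ is a Kummer cover of $\mathbb G_m$, so it is totally ramified at both ends. Hence $X/P$ is rational and the inertia group at a point $p_0$ above infinity is $B$. Let $\Omega$ be the sum of the $Q^3+1$ points above infinity. Then $\F(X)^P=\F(t)$, where
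\[ \operatorname{div}t=\Omega-(Q^3+1)p_0. \]

The wild ramification groups at $p_0$ are normal in $B$, so they are $P$ and $Z$, with upper jumps $\lambda$ and $1+1/D$. The permutation representation on $\Omega$ has $\chi_c=0$, that is
\[ (Q^2-1)\lambda+(Q^3-Q^2)(1+1/D)=Q^3+1. \]
Thus $(Q^2-1)\lambda=d$, and the lower jumps are $d$ and $Q^3+1$.

\medskip\noindent\textbf{The curve.}
Let $\varphi$ have at most simple poles, all in $\Omega$, and let $z\in Z$. Then $z\varphi-\varphi$ vanishes to order at least $Q^3$ at $p_0$, so it is a multiple of $1/t$. Three conjugates of $Z$ generate $\SU_3(Q)$ \cite{Har}. Hence the conjugates of $1/t$ span a module $\mathcal M$ of dimension at most $3$. It is nontrivial, so it is a Frobenius twist of the natural module.

Choose a basis $1/t,w/t,v/t$ of $\mathcal M$ in which $T$ is diagonal and $P$ acts by
\[ w\mapsto w+\alpha,\qquad v\mapsto v+\alpha^Qw+\beta\qquad(\alpha\in\F_{Q^2},\ \beta^Q+\beta=\alpha^{Q+1}). \]
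The only pole of $v$ and $w$ is $p_0$. The order of the pole of $v$ is $Q^3+1$. It is odd, so that of $w$ is $Q^3+1-d=Qd$.

The functions $w^{Q^2}+w$ and $v^Q+v+w^{Q+1}$ are $P$-invariant. They are thus polynomials in $t$, of degree $d$ and at most $Q$ respectively. From the pole orders, $T$ acts on them as on $t^d$ and $t^{Q+1}$. As $T$ acts faithfully on $t$, we get
\[ w^{Q^2}+w=ct^d,\qquad v^Q+v=w^{Q+1}. \]
So $X$ is the curve of Giulietti and Korchm\'aros \cite{GK}.

Let $\xi\in\F$ have order $d(Q^2-1)$. The map $(t,w,v)\mapsto(\xi t,\xi^dw,\xi^{d(Q+1)}v)$ is an automorphism of $X$. It acts on $\mathcal M$ as a multiple of a unitary similitude, so it normalizes $\SU_3(Q)$. It therefore induces an affine map of $\A^1$, whose multiplier $\xi^{Q^2-1}$ has order $d$. This map preserves $U$, which is the only irreducible representation of $S$ of degree $D$.

Adding a multiple of $x$ to $g'$, we may put the fixed point of this map at $0$. By Fourier inversion, the reduced form of $g'$ is invariant under the $d$-th roots of unity. So it is a multiple of $x^d$.
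\end{proof}

Since $\cL(g)$ is an additive pull-back of $\cL(g')$, Proposition \ref{finite} is proved. Theorem \ref{bool} and Corollary \ref{cor2} now follow from Lemma \ref{moment} and Propositions \ref{infinite} and \ref{finite}.

\section{From the components to the function}\label{s7}

\begin{proposition}\label{nonquad}
Theorem \ref{geom} holds when $f$ is not a quadratic polynomial.
\end{proposition}

\begin{proof}
Write $f=c+\sum L_\varepsilon(\varepsilon)$ with additive polynomials $L_\varepsilon$. The reduced form of $bf$ is $\sum L_\varepsilon^*(b)\varepsilon$. It is a quadratic polynomial for only finitely many $b$.

The function $f$ stays geometrically APN over infinitely many extensions $\F_{q'}$. Over these fields, $f(x)+f(y)+f(z)+f(x+y+z)$ has $3q'^2+O(q')$ zeros. By orthogonality of characters,
\[ \sum_{b\in\F_{q'}^*}M(bf)=2q'+O(1). \]
By Theorem \ref{bool}, there are infinitely many $b$ with $bf\sim A_b^d$. We may suppose that $d$ and the degree $n=2^e$ of $A_b$ do not depend on $b$.

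We claim that infinitely many $A_b$ are proportional to one monic polynomial $A$, and that $A\in\F_q[x]$. For $d=-1$ this is clear: for almost all of these $b$, the roots of $A_b$ are the finite poles of $f$.

Let $d=D+1$ with $D=Q(Q-1)$. The set of our $b$ is constructible, hence cofinite. Fix $b_1$ in it, take $b_2$ outside a suitable finite set, and put $b_3=b_1+b_2$. The corresponding polynomials satisfy
\begin{equation}\label{sum}
A_1^d+A_2^d+A_3^d\sim0.
\end{equation}
We show in three steps that they are proportional. Write $c_i$ for the coefficient of $x^{2^i}$ in $A_b$, and put $r=c_1/c_0$.

\medskip\noindent\textbf{The ratio $r$.}
We show that $r_1=r_2=r_3$, which is trivial if $e=0$. Let $e\geq1$ and $j=n(Q^2-2Q)$. In $A_b^d=A_bA_b^QA_b^{2Q}\cdots A_b^{Q^2/2}$, the monomials $x^{j+Q+1}$, $x^{j+Q+2}$ and $x^{j+2Q+1}$ have coefficients
\[ \beta=c_0^{Q+1}c_e^{Q^2-2Q},\qquad\beta r,\qquad\beta r^Q. \]
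No other exponent of $A_b^d$ differs from one of these by a factor which is a power of $2$. So the three coefficients are additive in $b$. It follows that $\beta_1(r_1+r_3)=\beta_2(r_2+r_3)$ and $\beta_1(r_1+r_3)^Q=\beta_2(r_2+r_3)^Q$. We may choose $b_2$ with $\beta_2/\beta_1\notin\F_Q$, and then $r_1=r_2=r_3$.

\medskip\noindent\textbf{Reduction to cubes.}
The derivative of the reduced form of $A_b^d$ is
\begin{equation}\label{der}
c_0A_b^D+(rc_0A_b^D)^{1/2}+(\text{terms of degree less than }nd/4).
\end{equation}
By \eqref{sum}, the sum of the three polynomials $c_0A_b^D$ has degree less than $nQ^2/4$. Taking a $Q$-th root, we get a combination of the $A_\nu^{Q-1}$, with nonzero coefficients, of degree less than $nQ/4$. Differentiating and taking a square root replaces $Q$ by $Q/2$ in this statement. So, after making the $A_\nu$ monic,
\[ \deg\big(w_1A_1^3+w_2A_2^3+w_3A_3^3\big)<n,\qquad w_1w_2w_3\neq0. \]

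\medskip\noindent\textbf{The coefficients.}
Let $\gamma_i\in\F^3$ list the coefficients of $x^{2^i}$ in the three monic polynomials, with $\gamma_{-1}=0$. For $y\in\F^3$ put $\langle y\rangle=\sum w_\nu y_\nu$, and multiply vectors coordinatewise. The terms $x^{2n+2^i}$ and $x^{n+2^i}$ give
\[ \langle\gamma_i\rangle=0,\qquad\langle\gamma_i\gamma_{e-1}^2+\gamma_{i-1}^2\rangle=0\qquad(0\leq i\leq e), \]
the second equation being trivial for $i=e$. Take a basis $1,y$ of the kernel of $\langle\cdot\rangle$. The coordinates of $y$ are distinct, so $\langle y^2\rangle\neq0$. Adding a constant to $y$, we may suppose that $\langle y^3\rangle=0$.

With $\gamma_i=\lambda_i+\mu_iy$, the second equation becomes $\lambda_i\mu_{e-1}^2=\mu_{i-1}^2$. If $\mu_{e-1}\neq0$, then $\lambda_0=0$. Hence $\mu_0\neq0$ by separability, and so $\lambda_1\neq0$. This contradicts $\gamma_1=r\gamma_0$. So $\mu_{e-1}=0$, and all the $\mu_i$ vanish.

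Thus the $A_\nu$ differ only by their constant terms. The vector $t$ of these terms satisfies $\langle t\rangle=\langle t^2\rangle=0$, so it is constant. The $A_\nu$ are equal.

Two distinct monic polynomials of degree $n$ have $D$-th powers which differ in degree at least $nQ(Q-2)>nD/2$. By \eqref{der}, $A$ is therefore determined by $f$. So $A\in\F_q[x]$, and the claim is proved.

\medskip
We now have $bf\sim\kappa(b)A^d$ for infinitely many $b$. Let $\varepsilon=x^{nD+1}$ in the Kasami case, and $\varepsilon=(x+p)^{-1}$ with $A(p)=0$ if $d=-1$. It occurs in $A^d$ with a coefficient $c'\neq0$, and no $\varepsilon^{2^i}$ with $i>0$ occurs. Hence $\kappa(b)=L^*(b)$, where $L(y)=L_\varepsilon(y/c')$. Thus $b(f+L(A^d))\sim0$ for infinitely many $b$, and $f+L(A^d)$ is affine. This property determines $L$, so $L\in\F_q[x]$.
\end{proof}

\section{Quadratic polynomials and the Gold functions}\label{s8}

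\begin{proposition}\label{quad}
Theorem \ref{geom} holds, with a Gold exponent, when $f$ is a quadratic polynomial.
\end{proposition}

Remove the affine terms of $f$, and put
\[ B(x,u)=f(x+u)+f(x)+f(u)=\sum_{i\neq j}c_{ij}x^{2^i}u^{2^j}=\sum_{i=0}^n\beta_i(u)x^{2^i}, \]
with $c_{ij}=c_{ji}$ and $\beta_n\neq0$. The hypothesis says that the lines $x=0$, $u=0$ and $x=u$ are the only absolutely irreducible components of $B=0$ defined over $\F_q$.

The ring of additive polynomials is left and right Euclidean. So, up to affine terms, we can write $f=L\circ f_1\circ A$ with additive $L,A\in\F_q[x]$, where $f_1$ has no additive factor of degree greater than $1$ on either side, even over $\F$. The polynomial $A$ has no root $u_0\in\F_q^*$, since the line $u=u_0$ would be a component. So $A$ permutes infinitely many of the extensions over which $f$ is geometrically APN. Counting points over them shows that $f_1$ is geometrically APN.

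We replace $f$ by $f_1$, and we must show that $f=cx^{2^s+1}$. Now $\beta_0\neq0$, and $B(x,u_0)\neq0$ for $u_0\in\F^*$. Put
\begin{align*}
E(b,u)&=\sum_i(b\beta_i(u))^{2^{-i}}=\sum_{j=1}^s\big(a_j(b)u^{2^j}+(a_j(b)u)^{2^{-j}}\big),\\
z(b,x,u)&=\sum_i\sum_{l=1}^i\big(b\beta_i(u)x^{2^i}\big)^{2^{-l}},
\end{align*}
where $a_j(b)=\sum_i(bc_{i,i+j})^{2^{-i}}$ and $a_s\neq0$. The $a_j$ have no common root in $\F^*$, and
\begin{equation}\label{ore}
z^2+z=bB(x,u)+xE(b,u).
\end{equation}

Let $u$ be transcendental. Let $N$ and $N^*$ be the sets of roots of $B(\cdot,u)$ and $E(\cdot,u)$. They are $\F_2$-spaces of dimension $n$, and $\langle x,b\rangle=z(b,x,u)$ is a perfect, Galois invariant pairing between them (Ore's pairing, see \cite{Poo}).

By an \emph{orbit} we mean an orbit of the Galois group of $\F(u)$. A \emph{Frobenius element} is an automorphism over $\F_q(u)$ which acts on $\F$ by the $q$-th power. An orbit is \emph{stable} if one, and hence every, Frobenius element preserves it. The hypothesis reads:
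\begin{equation}\label{stable}
\text{the only stable orbits in $N$ are $\{0\}$ and $\{u\}$.}
\end{equation}
Define $t$, $k$, $\alpha$ and $\alpha'$ by
\[ \deg\beta_0=2^t,\quad\deg f=2^n+2^{n-k},\quad\alpha=\min\{i:c_{i,i+s}\neq0\},\quad\alpha'=s-t. \]
Then $\alpha=0$ if and only if $\alpha'=0$. We show that $\alpha=0$ leads to a Gold function, and then that $\alpha>0$ is impossible.

\begin{lemma}\label{odd}
If $\alpha=0$, then $\deg f=2^s+1$.
\end{lemma}

\begin{proof}
Take an absolute value with $|u|<1$, and let $N'$ be the space of roots with $|x|\leq1$. Since $B\equiv u\beta_0(x)\pmod{u^2}$, it has $2^s$ elements.

Let $x\in N\setminus N'$, and let $Y$ be a variable on the closed unit disc. Put $w=\beta_0(x+Y)\epsilon$. As $\deg\beta_j\leq2^{s+j}$, the equation $B(x+Y,u+\epsilon)=0$ becomes
\[ w+\sum_{j\geq1}\gamma_j(Y)w^{2^j}=B(Y,u),\qquad\|\gamma_j\|\leq1,\quad\|B(Y,u)\|<1. \]
By Hensel's lemma it has a solution in the Tate algebra which vanishes for $Y\in N'$. This algebra is a domain, so all the points $(x+y,u)$ with $y\in N'$ lie on one component. Thus $x+N'$ lies in one orbit.

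Let $g$ be a Frobenius element. If $(1+g)x\in N'$ and $x\notin N'$, the orbit of $x$ is stable, against \eqref{stable}. So $(1+g)^{-1}N'\subset N'$. Comparing dimensions, we get equality, and so $gN'=N'$. This holds for every $g$, hence $N'$ is a union of orbits.

Let $\Delta\in\F[u][x]$ be the primitive polynomial with roots $N'$. It is additive in $x$, and $B=u\Delta\Delta'$. An irreducible factor $R$ of $\Delta'$ is a polynomial in $\Delta$ and $u$. So $\deg_xR\geq2^s$ and $\deg_uR\geq\deg_u\Delta$. If $R(u,x)$ divided $\Delta$, it would divide $\Delta/x$, and we would get
\[ 2^s>\deg_uR\geq\deg_u\Delta\geq\deg_xR\geq2^s. \]
So $\Delta'$ is symmetric, and so is $B'=u\Delta$. Hence $B'$ is bi-additive and alternating.

Consider the alternating bi-additive polynomials which vanish on $N'$ and whose terms $x^{2^i}u^{2^j}$ have $|i-j|\leq s$. In such a polynomial, the coefficient of $u$ has degree at most $2^s$ and is divisible by $\Delta(x,0)$. So it is a constant multiple of $\Delta(x,0)$. The polynomial is therefore a constant multiple of $B'$ plus the square of another such polynomial. By induction on the degree, $B=L(B')$ with $L$ additive. Our normalization gives $\deg L=1$, that is $n=s$.

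Now $\beta_n$ is separable. Suppose that it has a root $u_0\neq0$. As $B(x,u_0)\neq0$, Eisenstein's criterion shows that the roots which have a pole at $u_0$ are conjugate. They form at least half of $N$, so their orbit is stable, against \eqref{stable}. Hence $\beta_n=cu$.
\end{proof}

The next lemma is a case of the theorem of \cite{AJD1}. We give a short proof.

\begin{lemma}\label{gold}
If $\deg f=2^s+1$, then $f=cx^{2^s+1}$.
\end{lemma}

\begin{proof}
Let $Q=2^s$ and let $f$ be monic. Suppose that its second term is $cx^{2^i+2^j}$, with $c\neq0$ and $i<j<s$. Put $\gamma=Q-2^i-2^j$. The elements of $N$ are the Laurent series
\[ x_\lambda=\lambda u+c(\lambda^{2^i}+\lambda^{2^j})u^{-\gamma}+\cdots\qquad(\lambda\in\F_Q), \]
so we regard an orbit $O$ as a subset of $\F_Q$. The product of the $x+x_\lambda$ over $O$ is a polynomial in $x$ and $u$. Its homogeneous part of degree $|O|-1-\gamma$ gives
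\begin{equation}\label{power}
\sum_{\lambda\in O}(\lambda^{2^i}+\lambda^{2^j})\lambda^l=0\qquad(0\leq l<\gamma).
\end{equation}
If $j\leq s-2$, then $\gamma>Q/2$. An orbit containing some $\lambda$ with $\lambda^{2^i}\neq\lambda^{2^j}$ has more than $\gamma$ elements by \eqref{power}, so it is stable. This is a contradiction.

Let $j=s-1$, $a=i+1$ and $r=\gcd(a,s)$. Put $p_h=\sum_{O}\lambda^h$, and identify $h\in[1,Q-1]$ with its set of binary digits in $\mathbb Z/s$. Raising \eqref{power} to powers of $2$ gives the following rule. If $l$ is a digit of $h$, and $l+a,\dots,l+s-1$ are not all digits, then $p_h$ is unchanged when $2^l$ is replaced by $2^{l+a}$. In particular a digit can be moved by $a$ to an empty place. So $p_h$ depends only on the number of digits in each class modulo $r$.

If $r=1$, then $p_{2h}=p_h$ for all $h$. Every orbit is then invariant under squaring, hence stable, which is a contradiction.

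Let $r>1$, and let $h<Q-1$ have two digits in one class. We can choose a class with at least two digits and a different class which is not full. Rearrange the first so that it contains digits $l$ and $l+a$. Rearrange the second so that it has an empty place among $l+a+1,\dots,l+a+r-1$. The rule now lowers the number of digits, without changing $h$ modulo $2^r-1$.

So for $0<h<Q-1$, the sum $p_h$ depends only on $h$ modulo $2^r-1$. The indicator function of $O$ on $\F_Q^*$ is $\sum_{h=1}^{Q-1}p_h\lambda^{-h}$, and it is therefore constant outside $\F_{2^r}$. Thus $\F_Q\setminus\F_{2^r}$ lies in one orbit. This orbit is stable, which is again a contradiction.
\end{proof}

From now on $\alpha>0$. Take an absolute value with $|u|>1$, and logarithms in base $|u|$. Put
\[ \xi=\frac{2^{s+\alpha}-2^t}{2^\alpha-1}>2^s,\qquad e=\xi-2^t=2^s\,\frac{1-2^{-\alpha'}}{1-2^{-\alpha}}. \]
The first edge of the Newton polygon of $B(\cdot,u)$ joins the terms $(i,j)=(0,t)$ and $(\alpha,\alpha+s)$. The last edge joins $(n-k,n)$ and $(n,n-k)$. From the polygons of $B$ and $E$ we read the following facts.
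\begin{itemize}
\item The smallest nonzero roots have $\log|x|=-\xi$. With $0$, they form a space $N_0$ of dimension $\alpha$.
\item Let $N_1$ be the space of roots with $|x|\leq1$. The residue of $x/u$ identifies $N/N_1$ with $\F_{2^k}$.
\item If $b\in N_0^\perp$, then $|b|\leq1$. Every other $b\in N^*$ has $\log|b|=e$.
\end{itemize}

\begin{lemma}\label{theta}
The integer $\gcd(\alpha,\alpha')$ does not divide $k$. In each nonzero orbit of $N^*$, the proportion of elements lying in $N_0^\perp$ is at most
\[ \theta=\frac{e+2^{t+1}}{e+2^{s+\alpha-1}}. \]
We have $\theta\leq2^{1-\alpha}$ if $\alpha\leq\alpha'$, and $\theta<3\cdot2^{-\alpha}$ otherwise. In all cases $\theta\leq1/2$.
\end{lemma}

\begin{proof}
Take a Frobenius element which preserves the absolute value. Its fixed space on $N$ has dimension $1$, so its fixed space on $N/N_1$ has dimension at most $1$. Hence $\gcd(k,m)=1$.

Let $r=\gcd(\alpha,\alpha')$. The denominator of $\xi$ is $\nu=(2^\alpha-1)/(2^r-1)$. So the inertia orbits on $N_0\setminus\{0\}$ are the fibres of the residue $\zeta$ of $x^\nu u^{\nu\xi}$. This residue runs over the solutions of an equation $\zeta^{2^r-1}=c$ with $c\in\F_q^*$. If $\gcd(r,m)=1$, one solution lies in $\F_q$ and gives a stable orbit. So $\gcd(r,m)>1$, and $r$ does not divide $k$. In particular $\alpha,\alpha'\geq2$.

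Let $b\in N^*$ be nonzero. It is transcendental, so $a_s(b)\neq0$. At a finite place where $|b|>1$, the equation $E(b,u)=0$ gives $|b\beta_0(u)|\leq|b|^{1/2}$. So $a_s(b)\beta_0(u)^{2^{1-\alpha}}$ is integral over $\F[u]$, and the mean of its logarithm over an orbit is nonnegative.

If $b\notin N_0^\perp$, then $\log|a_s(b)|=2^{-\alpha}e$. If $b\in N_0^\perp$, the second expression of $E$ gives $\log|a_s(b)|\leq-2^{s-1}$. The proportion $\theta'$ thus satisfies
\[ (1-\theta')2^{-\alpha}e-\theta'2^{s-1}+2^{t+1-\alpha}\geq0, \]
that is $\theta'\leq\theta$. The bounds on $\theta$ follow by substituting the value of $e$.
\end{proof}

Put $h=\max(e/2,2^{s-1})$. For $b\in N^*\setminus N_0^\perp$, let
\[ Z_b=\{x\in N:\log|E(b,x)|\leq h\}. \]
This is a subspace containing $u$. By the last proof, $\log|E(b',x)|\leq2^{s-1}$ for $b'\in N_0^\perp$ and $x\in N$. So $Z_b$ depends only on $b$ modulo $N_0^\perp$. Call $x\in N$ \emph{good} if it lies in no $Z_b$.

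\begin{lemma}\label{good}
Fewer than $\theta2^n$ roots are good.
\end{lemma}

\begin{proof}
We first show that if $x$ is good, then $x+N_0$ lies in one orbit. Choose a radius $\delta$ slightly less than $|u|^{-h}$, so that $\delta|E(b,x)|>1$ for all $b\notin N_0^\perp$. The space $N_\delta=\{y\in N:|y|\leq\delta\}$ contains $N_0$. Consider the affinoid curve
\[ \mathcal X:\quad B(x+y,u+\epsilon)=B(y,u)+B(x,\epsilon)+B(y,\epsilon)=0,\qquad|y|,|\epsilon|\leq\delta. \]
The second term has norm at most that of the first, and the third has smaller norm. By Weierstrass preparation, $\mathcal X$ is finite over the $\epsilon$-disc. It is \'etale, since $\beta_0(u+\epsilon)$ is a unit.

Let $b\notin N_0^\perp$. We have $\|bB(y,\epsilon)\|\leq|b|\delta^3<1$. By \eqref{ore}, the function
\[ w=z(b,y,u)+z(b,\epsilon,x)+\sum_{l\geq0}(bB(y,\epsilon))^{2^l} \]
satisfies $w^2+w=E(b,x)\epsilon$ on $\mathcal X$. This double cover of the $\epsilon$-disc is a disc, so it is connected. Each component of $B=0$ cuts out an open and closed part of $\mathcal X$, which has constant degree over this disc. Comparing its fibres over $(w,\epsilon)=(0,0)$ and $(1,0)$, we get for every orbit $O$
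\[ \sum_{y\in N_\delta}1_O(x+y)(-1)^{\langle y,b\rangle}=0\qquad(b\notin N_0^\perp). \]
Hence $1_O$ is constant on $x+N_0$.

Now let $O$ be an orbit other than $\{0\}$ and $\{u\}$, let $O'\neq O$ be its image under Frobenius, and put $\varphi=1_O-1_{O'}$. The Fourier transform of $\varphi$ is constant on the orbits of $N^*$ and vanishes at $0$. Let $\psi$ be the mean of $\varphi$ on the cosets of $N_0$. By Parseval's formula and Lemma \ref{theta}, $\|\psi\|^2\leq\theta\|\varphi\|^2$. As $\psi=\varphi$ at good points, $O\cup O'$ contains at most $2\theta|O|$ of them. Summing over $O$, we find at most $\theta(2^n-2)$ good roots.
\end{proof}

\begin{lemma}\label{k1}
If $\alpha>0$, then $k=1$.
\end{lemma}

\begin{proof}
Suppose first that $k$ does not divide $\alpha'$. Let $x/u$ have residue $\lambda\notin\F_{2^{\alpha'}}$, and let $b\notin N_0^\perp$. The two largest terms of $E(b,u)$ have logarithm $\xi$, and they cancel. In $E(b,x)$ they are multiplied by $\lambda^{2^t}$ and $\lambda^{2^s}$, which are distinct. So $\log|E(b,x)|=\xi>h$. At least half of the roots are good, against Lemma \ref{good}.

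Suppose now that $k\geq2$ divides $\alpha'$. By Lemma \ref{theta}, $\alpha'\geq2k$ and $\alpha\neq k$. For $x\in N_1$ we have $|E(b,x)+b\beta_0(x)|\leq|b|^{1/2}$. So for every $b$, the space $Z_b\cap N_1$ equals
\[ N_2=\{x\in N_1:\log|\beta_0(x)|\leq h-e\}. \]

For each root $x_0$ of $\beta_0$, the product of the $x+x_0$ over $N\setminus\{0\}$ is a nonconstant polynomial in $u$ divided by $\beta_n(u)$. Therefore
\[ \sum_{x\in N\setminus\{0\}}\log|\beta_0(x)|>-2^{t+n-k}. \]
The roots outside $N_1$ contribute $2^t(2^n-2^{n-k})$, and the others contribute at most $0$. The nonzero elements of $N_2$ contribute at most $h-e$ each, and those of $N_0$ at most $-2\xi<2(h-e)$. Hence
\[ |N_2|\,(e-h)<2^{t+n}. \]
Note that $e-h\geq2^{s-2}$, and that $e-h\geq2^{s-1}$ if $\alpha\leq\alpha'$.

If $\alpha<k$, then $|N_2|<2^{n+1-\alpha'}$, so $|N_2|\leq2^{n-2k}$ and $|Z_b|\leq2^{n-k}$. There are fewer than $2^{k-1}$ spaces $Z_b$, so at least half of the roots are good.

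If $\alpha>k$, then $|N_2|<2^{n+2-\alpha'}\leq|N_1|$. The elements of $N_1\setminus N_2$ and their translates by $u$ give at least $2^{n-k}$ good roots. But $\theta\leq2^{-k}$ by Lemma \ref{theta}. Both cases contradict Lemma \ref{good}.
\end{proof}

\begin{lemma}\label{last}
The case $\alpha>0$, $k=1$ is impossible.
\end{lemma}

\begin{proof}
We now take $b$ as the variable. Let $K$ be the space of roots of $E(b,\cdot)$, of dimension $2s$. By \eqref{ore}, $\Theta(u)=z(b,u,u)$ is a Galois invariant quadratic form $K\to\F_2$. Its polar form is Ore's pairing for the self-adjoint $E(b,\cdot)$, so it is nondegenerate.

The nonzero orbits in $K$ and those in $N^*$ both correspond to the components of $E=0$ other than the axes. The number of stable orbits is the mean number of fixed points of a Frobenius element, and this is the same for $N$ and $N^*$. So $K$ has exactly one nonzero stable orbit $O$.

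\medskip\noindent\textbf{A criterion of conjugacy.}
Fix any absolute value which is trivial on $\F$. Let $u,y\in K$ and $\delta$ satisfy $|y|\leq\delta<|u|$ and $|u|>1$, and suppose that $E(b,\cdot)$ has norm less than $1$ on the disc of radius $\delta$. We claim that if $\Theta(u+y)=\Theta(u)$, then $u$ and $u+y$ are conjugate.

Put $v=u+Y$ with $|Y|\leq\delta$, and work in the Tate algebra in $Y^{2^{-n}}$. The function $\Delta=z(b,v,v)+\Theta(u)$ satisfies $\Delta^2+\Delta=vE(b,Y)$, so $\|\Delta\|<|u|^{1/2}$. We have
\[ z(\epsilon,v,v)=\sum_{l=1}^n(\epsilon P_l(v))^{2^{-l}},\qquad P_l(v)=\sum_{j<l\leq i}c_{ij}v^{2^i+2^j}. \]
Here $\deg P_l\leq2^n+2^{l-1}$, with equality for $l=n$ because $k=1$. With $w=(\epsilon P_n(v))^{2^{-n}}u^{-1/2}$, the equation $z(\epsilon,v,v)=\Delta$ becomes
\[ w+\sum_{j\geq1}\gamma_jw^{2^j}=\Delta u^{-1/2},\qquad\|\gamma_j\|\leq1. \]
By Hensel's lemma it has a solution $\epsilon(Y)$ which vanishes at $Y=0$ and $Y=y$. Then $z(b+\epsilon,v,v)\in\F_2$, so $E(b+\epsilon,v)=0$. The claim follows as in Lemma \ref{odd}.

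\medskip\noindent\textbf{The place $b=0$.}
Let $|b|<1$ and $\delta=|b|^{-1/\deg f}$. On the disc of radius $\delta$, the norm of $E(b,\cdot)$ is $1/\delta$. Let $K_0$ and $K_1$ be the spaces of roots with $|u|\leq\delta$ and $|u|<\delta$. By the Newton polygon they have dimensions $s+1$ and $s-1$. The form $\Theta$ is $0$ on $K_1$ and $1$ on $K_0\setminus K_1$, so $K_0=K_1^\perp$.

The nonzero element of $N_1^\perp$ is fixed by a Frobenius element and satisfies $|bu^{\deg f}|=1$. So $O$ meets $K_0\setminus K_1$, and $\Theta=1$ on $O$.

Let $g$ be a Frobenius element, and let $u\in(1+g)^{-1}K_0$ satisfy $\Theta(u)=0$. If $u\notin K_0$, the criterion shows that the orbit of $u$ is stable, which is impossible. So $u\in K_1$. But a quadratic form on a space of dimension at least $s+1$ has at least $2^{s-1}$ zeros. Hence $K_1\subset(1+g)^{-1}K_0$, and so $gK_1=K_1$. Thus $K_1$ and $K_0$ are unions of orbits, and $O\subset K_0$.

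\medskip\noindent\textbf{The place $b=\infty$.}
Let $|b|>1$, and let $K_2$ be the space of roots with $|y|<1/|b|$. By the Newton polygon, it has dimension $s-t$, and the roots with $|y|\leq1$ form a space of dimension $s+t$. The sizes of the terms of $z$ show that the second space is $K_2^\perp$, and that $\Theta$ vanishes on $K_2$. By Lemma \ref{theta}, every component other than the axes has a branch on which $b$ and $u$ both have a pole. So no nonzero orbit lies in $K_2^\perp$.

Take $u\in O\setminus K_2^\perp$. By the criterion, $u+y\in O$ for every $y\in K_2$ orthogonal to $u$. So $K_2\cap K_0$ has index at most $2$ in $K_2$. If the index were $2$, a Frobenius element preserving the absolute value would have the eigenvalue $1$ on $K_2$. This would give a nonzero stable orbit with $\Theta=0$.

So $K_2\subset K_0$, that is $K_1\subset K_2^\perp$. Hence $K_1=0$ and $s=1$, which contradicts $s>\alpha'\geq2$.
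\end{proof}

Lemmas \ref{k1} and \ref{last} show that $\alpha=0$. Lemmas \ref{odd} and \ref{gold} then prove Proposition \ref{quad}, and Theorem \ref{geom} is complete.

\section{CCZ-equivalence}\label{s9}

\begin{proof}[Proof of Theorem \ref{main}]
Let $n=\deg f$. If $c$ is small, then $q$ is large and $\phi\neq0$. Suppose that $f$ is not geometrically APN. We get an absolutely irreducible surface over $\F_q$ of degree $O(n)$, on which $\phi$ vanishes. By \cite{GL} it has
\[ q^2+O(n^2q^{3/2}+n^4q) \]
rational points, with an absolute implied constant. Only $O(n^2q)$ of them lie on the three planes $(x+y)(y+z)(z+x)=0$ or involve a pole of $f$. If $c$ is small enough, some other point remains, and $F$ is not APN.

So $f$ is geometrically APN, and $f=L(A^d)+A_1$ by Theorem \ref{geom}. The polynomial $A$ permutes $\F_q$, since otherwise some $f(x+a)+f(x)$ with $a\neq0$ would be constant.

Let $d>0$. If $L$ were not bijective, a nonzero component of $F$ would be affine. This is impossible for an APN function when $q>4$ \cite[Ch.~11]{Car}. So $F$ is EA-equivalent to $x^d$.

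Let $d=-1$. By homogeneity, $x^{-1}+y^{-1}+z^{-1}+(x+y+z)^{-1}$ takes every value in $\F_q^*$. So $L$ has no root in $\F_q^*$, and $F$ is EA-equivalent to an APN function equal to $x^{-1}$ for $x\neq0$. Likewise $x^{-1}+y^{-1}+(x+y)^{-1}$ takes every value in $\F_q^*$, which forces the value $0$ at $x=0$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor1}]
Let $f\in\F_q[x]$ be exceptional. The previous proof, applied over a large extension, shows that $f$ is geometrically APN over that extension, hence over $\F_q$. So $f=L(A^d)+A_1$ over $\F_q$, and $d\neq-1$ because $f$ has no finite pole. Thus $f$ is EA-equivalent, and so CCZ-equivalent, to a Gold or Kasami function on every extension with more than four elements on which it is APN.

Let $m$ be even. The inverse function is then not APN. The APN Gold and Kasami functions have bent components \cite{Car,DD}, and so does every function EA-equivalent to them. A bent component is not balanced, so none of these functions is a permutation.
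\end{proof}

\end{document}
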